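# Gaussian limits for degenerate diffusions under first moments, and the quenched Kipnis–Varadhan theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that solutions of $w\,\partial_tu=\operatorname{div}(w\,a\nabla u)$, with real, time-dependent, stationary ergodic coefficients, are almost surely asymptotically Gaussian in $L^1$ as soon as $w$ and $1/w$ have finite means. We also answer the 1986 question of Kipnis and Varadhan: their invariance principle for reversible Markov chains holds from almost every starting point. As a consequence, the random conductance model satisfies the quenched invariance principle under first moments in every dimension.

## 1. Introduction

Baadi [8] studies the equation

$$w(x)\,\partial_tu=\operatorname{div}\big(w(x)\,a(t,x)\nabla u\big)\quad\text{on }\mathbb R\times\mathbb R^d,\tag{1.1}$$

where $a$ is uniformly elliptic and $w$ is an $A_2$ weight. He shows that Gaussian upper bounds are equivalent to Moser's local boundedness estimates. For real $a$ he obtains two-sided Gaussian bounds; see also [6].

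How degenerate can the medium be before diffusion stops being Gaussian? For stationary media, the expected answer is that first moments suffice:

$$\mathbb Ew<\infty,\qquad \mathbb Ew^{-1}<\infty.\tag{1.2}$$

This is the $A_2$ condition at infinite scale only. Moser's estimates cannot reach it. For $d\ge3$, local boundedness with $w\in L^p$, $w^{-1}\in L^q$ and $1<p,q<\infty$ requires $1/p+1/q<2/(d-1)$ in general [5]. We prove three Gaussian limit theorems that use no regularity theory.

### The parabolic equation

Let $\tau_{t,x}$ be a jointly measurable, measure-preserving, ergodic action of $\mathbb R\times\mathbb R^d$ on a standard probability space $(\Omega,\mathbb P)$. For a function $g$ on $\Omega$, write $g(t,x)=g(\tau_{t,x}\omega)$.

Let $w>0$ be invariant under time shifts and satisfy (1.2). Normalize $\mathbb Ew=1$. Let $a$ be a real random matrix, not necessarily symmetric, with $|a|\le\Lambda$ and $a\xi\cdot\xi\ge\lambda|\xi|^2$ for constants $\lambda,\Lambda>0$. Write $dw=w\,dx$, and let $\Gamma(t,s)$ be the fundamental solution operators of (1.1), recalled in §4.1.

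**Theorem 1.** *There is a deterministic positive definite matrix $\Sigma$ with the following property. Let $\gamma_t$ be the centred Gaussian density with covariance $t\Sigma$. Almost surely, for every $f\in L^1_w(\mathbb R^d)$,*

$$\lim_{t\to\infty}\Big\|\Gamma(t,0)f-\Big(\int f\,dw\Big)\gamma_t\Big\|_{L^1_w}=0 .$$

Earlier local limit theorems give locally uniform convergence, but need higher moments. Chiarini and Deuschel [14] treat static symmetric coefficients with moments of orders $p$ and $-q$, where $1/p+1/q<2/d$. Time-dependent lattice models are treated in [2]. For the constant speed walk on the lattice, that condition is essentially optimal for pointwise convergence [4]. This is why Theorem 1 is stated in $L^1$. Under first moments, Ba and Mathieu [7] proved an invariance principle for static *periodic* weights.

### The Kipnis–Varadhan problem

Let $(\xi_n)$ be a Markov chain on a measurable space $\mathcal S$, with kernel $P$ and a reversible ergodic probability measure $\mu$. A function $f\in L^2(\mu)$ satisfies the Kipnis–Varadhan condition if

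$$\langle f,u\rangle_\mu^2\le C\,\langle u,(I-P)u\rangle_\mu\qquad\text{for all }u\in L^2(\mu).\tag{KV}$$

Let $Z_1,Z_2,\dots$ be random vectors such that, given the past up to time $n$, the law of $(\xi_{n+1},Z_{n+1})$ is a fixed kernel evaluated at $\xi_n$. Put $X_n=Z_1+\dots+Z_n$. The basic example is $Z_{n+1}=f(\xi_n)$.

**Theorem 2.** *Suppose that $\mathrm E_\mu|Z_1|^2<\infty$ and that each component of $f(x)=\mathrm E_xZ_1$ satisfies (KV). Then for $\mu$-almost every $x$, under $\mathrm P_x$, the process $(n^{-1/2}X_{\lfloor nt\rfloor})_{t\ge0}$ converges in law in the Skorokhod space to Brownian motion with covariance $\lim n^{-1}\mathrm E_\mu X_nX_n^T$.*

Kipnis and Varadhan [19] proved convergence under $\mathrm P_\mu$ (see also [16]), and asked in their Remark 1.7 whether it holds from almost every point. The question is stated as a conjecture in [22].

Improving on Derriennic and Lin [17], Cuny and Peligrad [15] proved the central limit theorem from almost every point when the spectral measure $\rho_f$ satisfies

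$$\int\frac{(\log^+|\log(1-t)|)^2}{1-t}\,\rho_f(dt)<\infty .$$

Condition (KV) is $\int(1-t)^{-1}\rho_f(dt)<\infty$. Theorem 2 therefore removes the logarithmic factor and proves the conjecture. The continuous-time version is deduced in §2.1.

### Random conductances

Let $c_{xy}=c_{yx}\ge0$, for $x\ne y\in\mathbb Z^d$, be stationary and ergodic, and put $\pi_x=\sum_yc_{xy}$. The discrete-time walk jumps from $x$ to $y$ with probability $c_{xy}/\pi_x$. The constant and variable speed walks make the same jumps at rates $1$ and $\pi_x$ respectively.

**Theorem 3.** *Let $d\ge1$. Suppose that $\mathbb E\sum_xc_{0x}|x|^2<\infty$, and that the graph $\{c_{xy}>0\}$ almost surely has exactly one infinite component. For almost every environment in which $0$ belongs to that component, each of the three walks started at $0$ converges under diffusive scaling to a Brownian motion with deterministic covariance. The covariance is nondegenerate if $\mathbb E[1/c_{0,e_i}]<\infty$ for $i=1,\dots,d$.*

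In particular, for nearest-neighbour conductances, $\mathbb Ec_e+\mathbb Ec_e^{-1}<\infty$ suffices. This was known for $d\le2$ [11], and is the condition believed to be optimal [1, §3.1]. For $d\ge3$, the best previous general result I know is that of Bella and Schäffner [10], improving [3]. It requires moments of orders $p$ and $-q$ with $1/p+1/q<2/(d-1)$. Moments of orders $p$ and $-q$ with $p,q<1$ do not suffice [9].

Theorem 3 also covers long-range percolation with all nearest-neighbour edges present and any exponent $s>d+2$. The range $s>2d$ was obtained in [12].

Sections 2 and 3 prove Theorems 2 and 3. Section 4 proves Theorem 1 by a different method, since (1.1) is not reversible. Its notation is independent of the earlier sections.

## 2. Proof of Theorem 2

### 2.1 Reduction to the corrector

Let $\nu(dx,dy)=\mu(dx)P(x,dy)$, which is a symmetric measure. We write $\|\cdot\|$ for the norms of $L^2(\mu)$ and $L^2(\nu)$. Define

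$$\nabla u(x,y)=u(y)-u(x),\qquad DK(x)=\int K(x,y)P(x,dy),\qquad S_nK=\sum_{i<n}K(\xi_i,\xi_{i+1}).$$

A function on $\mathcal S$ is regarded as a function of the first variable. If $K\in L^2(\nu)$ is antisymmetric, then

$$\langle K,\nabla u\rangle_\nu=-2\langle DK,u\rangle_\mu .\tag{2.1}$$

Let $\mathcal G$ be the closure of $\{\nabla u:u\in L^2(\mu)\}$ in $L^2(\nu)$. Gradients of bounded functions are dense in $\mathcal G$.

In this section "a.s." refers to $\mathrm P_\mu$. Any a.s. statement also holds $\mathrm P_x$-a.s. for $\mu$-almost every $x$.

We use the following standard form of the Lyons–Zheng decomposition [21].

**Lemma 4.** *If $K\in L^2(\nu)$ is antisymmetric, then*

$$\mathrm E_\mu\max_{m\le n}|S_mK|^2+\mathrm E_\mu|S_nDK|^2\le Cn\|K\|^2 .$$

*Proof.* Put $m_i=K(\xi_i,\xi_{i+1})-DK(\xi_i)$ and $m_i^*=K(\xi_{i+1},\xi_i)-DK(\xi_{i+1})$. These are martingale differences for the chain and for its time reversal respectively, with variances at most $\|K\|^2$. We have

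$$2S_mK=\sum_{i<m}(m_i-m_i^*)+DK(\xi_0)-DK(\xi_m),\qquad S_nDK=S_nK-\sum_{i<n}m_i .$$

Apply Doob's inequality, and bound $\max_{m\le n}DK(\xi_m)^2$ by the corresponding sum. ∎

The main result of this section is the following.

**Proposition 5.** *Let $F\in\mathcal G$. For $\mu$-almost every $x$, $n^{-1/2}\max_{m\le n}|S_mF|\to0$ in $\mathrm P_x$-probability.*

*Proof of Theorem 2, assuming Proposition 5.* By (KV), the Riesz representation theorem and (2.1), there is $F$ with components in $\mathcal G$ such that $DF=f$. Then $M_n=X_n-S_nF$ is a square-integrable martingale under $\mathrm P_x$ for almost every $x$.

The conditional covariance of its $(i+1)$st increment is an integrable function of $\xi_i$. The same holds for the conditional second moment of that increment on the event that its size exceeds a fixed integer. By the ergodic theorem, $n^{-1}\langle M\rangle_n\to\mathrm E_\mu M_1M_1^T$ a.s., and the conditional Lindeberg condition holds a.s. These two conditions imply the invariance principle for $M$ under $\mathrm P_x$ [18, Theorem VIII.3.33]. Proposition 5 transfers it to $X$.

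Finally, Lemma 4 and density give $\mathrm E_\mu|S_nF|^2=o(n)$, which identifies the covariance. ∎

**Continuous time.** Consider a reversible ergodic process with semigroup $e^{-tL}$, and let $f\in L^2(\mu)$ satisfy $\int\lambda^{-1}\rho_f(d\lambda)<\infty$ for the spectral measure of $L$. Take $Z_n=\int_{n-1}^nf(\xi_s)\,ds$. Its drift $\int_0^1e^{-sL}f\,ds$ satisfies (KV) for the ergodic kernel $e^{-L}$, because $(1-e^{-\lambda})/\lambda^2\le1/\lambda$. Also $\max_{i\le n}\int_i^{i+1}|f(\xi_s)|\,ds=o(\sqrt n)$ a.s. So $\int_0^tf(\xi_s)\,ds$ satisfies the invariance principle from almost every point.

### 2.2 A bounded overlap lemma

At time scale $4^k$ we shall write $F=F_k+\nabla g_k$, where $F_k$ has small drift and $g_k$ is small compared with $2^k$ on average. The difficulty is that the energy of $g_k$ does not tend to zero, so the chain might visit the rare set where $g_k$ is large.

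We construct nonlinear truncations of the $g_k$ whose energies are summable over $k$. The idea is related to Maz'ya's truncation proof of the capacitary strong-type inequality. The next lemma replaces the disjointness of level sets used there.

Put $\theta(z)=\int_0^zy^2(1-|y|)_+\,dy$. This function is $C^1$, odd and nondecreasing. It vanishes only at $0$, and $|\theta(z)|\le|z|$. For $\beta=(\beta_j)_{j\ge0}\in\ell^2$ and $k\ge0$, set

$$\alpha_k=\sum_{j<k}2^{j-k}\beta_j,\qquad s_k=\Big(\sum_{j\ge k}\beta_j^2\Big)^{1/2},\qquad z_k=\frac{\alpha_k}{1+s_k},\qquad \kappa_k=\frac{\theta'(z_k)}{1+s_k}.$$

**Lemma 6.** *For every $\beta\in\ell^2$, $\sum_k\kappa_k\le72$.*

*Proof.* For $k\ge l$ we have $\alpha_k=2^{l-k}\alpha_l+\sum_{l\le j<k}2^{j-k}\beta_j$. Young's convolution inequality gives

$$\Big(\sum_{k\ge l}\alpha_k^2\Big)^{1/2}\le2|\alpha_l|+s_l .$$

For $m\ge0$, let $J_m=\{k:|z_k|<1,\ 2^m\le1+s_k<2^{m+1}\}$. These sets contain every $k$ with $\kappa_k\neq0$. If $J_m$ is nonempty, take $l=\min J_m$ to obtain $\sum_{k\in J_m}\alpha_k^2\le36\cdot4^m$. On $J_m$ we have $\kappa_k\le8^{-m}\alpha_k^2$. Now sum over $m$. ∎

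### 2.3 Proof of Proposition 5

**Step 1: spectral decomposition.** Let $\Delta=I-P$. Then $0\le\Delta\le2$, $D\nabla=-\Delta$ and $\langle\nabla u,\nabla v\rangle=2\langle u,\Delta v\rangle$. For $j\ge0$, let $\mathcal H_j$ be the spectral subspace of $\Delta$ for the interval $(2\cdot4^{-j-1},2\cdot4^{-j}]$. For $u\in\mathcal H_j$,

$$\|u\|\le2^j\|\nabla u\|,\qquad\|\Delta u\|\le2^{-j}\|\nabla u\| .$$

The space $\mathcal G$ is the orthogonal sum of the closed spaces $\nabla\mathcal H_j$. Hence $F=\sum_j\nabla u_j$ with $u_j\in\mathcal H_j$ and $\sum_j\|\nabla u_j\|^2=\|F\|^2$.

Put $\beta_j=2^{-j}u_j$. Choose versions such that $F$ is antisymmetric and $\beta(x)\in\ell^2$ everywhere. Through $\beta(x)$, the quantities $\alpha_k,s_k,z_k$ become functions on $\mathcal S$. Define

$$g_k=\sum_{j<k}u_j=2^k\alpha_k,\qquad F_k=F-\nabla g_k,\qquad e_k=2^k\Big(\sum_{j\ge k}(\nabla\beta_j)^2\Big)^{1/2}.$$

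By orthogonality,

$$\|\alpha_k\|^2\le\sum_{j<k}4^{j-k}\|\nabla u_j\|^2,\qquad 4^k\|DF_k\|^2\le\sum_{j\ge k}4^{k-j}\|\nabla u_j\|^2=\|e_k\|^2 .$$

Therefore

$$\sum_k\big(\|\alpha_k\|^2+4^k\|DF_k\|^2+\|e_k\|^2\big)<\infty .\tag{2.2}$$

**Step 2: a summable Caccioppoli inequality.** Let $\Theta_k=\theta(z_k)$. For a pair $(x,y)$, put

$$\beta^r=(1-r)\beta(x)+r\beta(y),\qquad W_k(x,y)=\int_0^1\kappa_k(\beta^r)\,dr .$$

Lemma 6 gives $\sum_kW_k\le72$.

Along this segment, $\alpha_k$ is affine with slope $2^{-k}\nabla g_k$, and $s_k$ is Lipschitz with constant $2^{-k}e_k$. For almost every $r$, the derivative of $\theta(z_k)$ is $\kappa_k(\dot\alpha_k-z_k\dot s_k)$. Since $|z_k|<1$ wherever $\kappa_k\ne0$, integration gives

$$|2^k\nabla\Theta_k-W_k\nabla g_k|\le W_ke_k .\tag{2.3}$$

Using $F_k=F-\nabla g_k$, we obtain

$$W_kF_k^2\le W_k|F_k|(|F|+e_k)-2^kF_k\nabla\Theta_k .$$

Integrate against $\nu$. Young's inequality, (2.1) and $|\Theta_k|\le|\alpha_k|$ give

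$$\tfrac12\int W_kF_k^2\,d\nu\le\int W_k(F^2+e_k^2)\,d\nu+4^k\|DF_k\|^2+\|\alpha_k\|^2 .$$

The right side is summable, by (2.2) and $\sum_kW_k\le72$. Together with (2.3), this proves

$$\sum_k\int W_k\big(F_k^2+|\nabla g_k|^2\big)\,d\nu<\infty,\qquad\sum_k4^k\|\nabla\Theta_k\|^2<\infty .\tag{2.4}$$

**Step 3: $g_k$ is negligible along the path.** Since $2^k|\nabla s_k|\le e_k$, we also have $\sum_k4^k\|\nabla s_k\|^2<\infty$. Apply Lemma 4 with $n=4^k$ to $\nabla\Theta_k$ and to $\nabla s_k$. This gives

$$\sum_k\mathrm E_\mu\max_{i\le4^k}\Big(|\Theta_k(\xi_i)-\Theta_k(\xi_0)|^2+|s_k(\xi_i)-s_k(\xi_0)|^2\Big)<\infty .$$

Moreover $s_k(\xi_0)\to0$, and $\Theta_k(\xi_0)\to0$ a.s. by (2.2). So $s_k(\xi_i)$ and $\Theta_k(\xi_i)$ tend to zero a.s., uniformly in $i\le4^k$. The same then holds for $z_k(\xi_i)$. Writing $p_k=|\alpha_k|+s_k$, we conclude that

$$\max_{i\le4^k}p_k(\xi_i)\to0\quad\text{a.s.}\tag{2.5}$$

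**Step 4: removing large jumps.** Define

$$U_k=\{p_k\le\tfrac1{10}\},\qquad G_k=\{(x,y):p_k(x)\le\tfrac12,\ p_k(y)\le\tfrac12,\ |F(x,y)|\le2^k\},$$

and put $H_k=F_k\mathbf 1_{G_k}$. This function is bounded and antisymmetric.

Since $F\in L^2(\nu)$, we have $\max_{i<n}|F(\xi_i,\xi_{i+1})|=o(\sqrt n)$ a.s. By (2.5), a.s. for all large $k$,

$$\xi_i\in U_k\quad\text{and}\quad(\xi_i,\xi_{i+1})\in G_k\qquad\text{for all }i<4^k .\tag{2.6}$$

The quantity $p_k$ is a seminorm of $\beta$, and $\kappa_k\ge\alpha_k^2/7$ whenever $p_k\le\frac12$. Hence $W_k\ge c(\alpha_k(x)^2+\alpha_k(y)^2)$ on $G_k$. By (2.4),

$$\sum_k\int\big(\alpha_k(x)^2+\alpha_k(y)^2\big)H_k^2\,d\nu<\infty .\tag{2.7}$$

We next claim that, for $x\in U_k$ and $(x,y)\notin G_k$,

$$2^k|F_k|\le C\big(2^k|F|\mathbf 1_{\{|F|>2^k\}}+e_k^2+W_k|\nabla g_k|^2\big).\tag{2.8}$$

If $p_k(y)\le\frac12$, then $|F|>2^k\ge|\nabla g_k|$, and (2.8) is clear.

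Otherwise $|\nabla g_k|+e_k\ge\frac25\,2^k$. Since $|F_k|\le|F|\mathbf 1_{\{|F|>2^k\}}+2^k+|\nabla g_k|$, it suffices to bound $2^k(2^k+|\nabla g_k|)$. There are two cases.

- If $e_k\ge|\nabla g_k|$, then $2^k\le5e_k$, so this quantity is at most $30e_k^2$.
- If $e_k<|\nabla g_k|$, then $\delta:=2^{-k}|\nabla g_k|\ge\frac15$. For $0\le r\le1/(5\delta)$ we have $p_k(\beta^r)\le\frac1{10}+2\delta r\le\frac12$. Over this range, $\alpha_k(\beta^r)$ crosses an interval of length $\frac15$ at speed $\delta$. Thus $W_k\ge c/\delta$, and $W_k|\nabla g_k|^2\ge c\,2^k|\nabla g_k|\ge\frac c6\,2^k(2^k+|\nabla g_k|)$.

This proves (2.8). The $\nu$-integrals of its right side are summable, by (2.2), (2.4) and $\sum_k2^k|F|\mathbf 1_{\{|F|>2^k\}}\le2F^2$.

When (2.6) holds,

$$2^{-k}S_{4^k}|DH_k|\le2^{-k}S_{4^k}|DF_k|+2^{-k}S_{4^k}\big[\mathbf 1_{U_k}D(|F_k|\mathbf 1_{G_k^c})\big].$$

The first term on the right has $L^2(\mathrm P_\mu)$ norm at most $2^k\|DF_k\|$, which is square summable. The second has summable expectations, by (2.8). Hence

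$$2^{-k}S_{4^k}|DH_k|\to0\quad\text{a.s.}\tag{2.9}$$

**Step 5: the quadratic variation.** Put $K_k(x,y)=(\alpha_k(x)+\alpha_k(y))H_k(x,y)$. This function is antisymmetric, and $\sum_k\|K_k\|^2<\infty$ by (2.7). Lemma 4 gives $2^{-k}S_{4^k}DK_k\to0$ a.s.

On $G_k$ we have $F=H_k+2^k\nabla\alpha_k$, and off $G_k$ we have $H_k=0$. So everywhere

$$H_k^2\le F^2-2^{k+1}H_k\nabla\alpha_k=F^2-2^{k+1}K_k+2^{k+2}\alpha_k(x)H_k .$$

Apply $4^{-k}S_{4^k}D$ to this inequality. The first term tends to $\|F\|^2$ by the ergodic theorem. We have just shown that the second tends to zero. The third tends to zero by (2.5) and (2.9). Thus

$$\limsup_k4^{-k}S_{4^k}D(H_k^2)\le\|F\|^2\quad\text{a.s.}\tag{2.10}$$

**Step 6: conclusion.** Under every $\mathrm P_x$, the process $N_n^k=S_n(H_k-DH_k)$ is a martingale with $\langle N^k\rangle_n\le S_nD(H_k^2)$. When (2.6) holds and $n\le4^k$,

$$S_nF=N^k_n+S_nDH_k+g_k(\xi_n)-g_k(\xi_0).$$

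By (2.5) and (2.9), $\max_{n\le4^k}|S_nF-N_n^k|=o(2^k)$ a.s.

Stop $N^k$ just before its predictable variation exceeds $v4^k$. Doob's inequality then gives

$$\mathrm P_x\Big(\max_{n\le4^k}|N_n^k|>r2^k\Big)\le\frac v{r^2}+\mathrm P_x\big(\langle N^k\rangle_{4^k}>v4^k\big).$$

By (2.10), for almost every $x$ the last term tends to zero whenever $v>\|F\|^2$. So for almost every $x$ and all $r>0$,

$$\limsup_k\mathrm P_x\Big(\max_{n\le4^k}|S_nF|>2r\,2^k\Big)\le\frac{\|F\|^2}{r^2}.\tag{2.11}$$

Choose bounded functions $\phi_l$ with $\nabla\phi_l\to F$, and apply (2.11) to each $F-\nabla\phi_l$. Since $|S_n\nabla\phi_l|\le2\sup|\phi_l|$, the left side of (2.11) is zero for every $r>0$. The maximum is monotone in $n$, so the convergence extends from the sequence $4^k$ to all $n$. ∎

## 3. Proof of Theorem 3

Let $\mathcal C_\infty$ be the infinite component and $X_n$ the discrete-time walk. Put $\xi_n=\tau_{X_n}\omega$ and $Z_n=X_n-X_{n-1}$. Let $\mu$ be the probability measure proportional to $\pi_0\mathbf 1_{\{0\in\mathcal C_\infty\}}\mathbb P$.

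By stationarity and $c_{xy}=c_{yx}$, the triples $(\xi_0,\xi_1,Z_1)$ and $(\xi_1,\xi_0,-Z_1)$ have the same law under $\mathrm P_\mu$. In particular $\mu$ is reversible.

It is also ergodic. If $Pu=u$, then $\nabla u=0$, so $u(\tau_x\omega)$ is constant over $x\in\mathcal C_\infty$. By uniqueness of the infinite component, this constant is a shift-invariant function of $\omega$. It is therefore deterministic.

The moment assumption gives $\mathrm E_\mu|Z_1|^2<\infty$. The symmetry above gives

$$\langle f,u\rangle_\mu=-\tfrac12\mathrm E_\mu[Z_1\nabla u(\xi_0,\xi_1)],$$

so (KV) follows from Cauchy–Schwarz. Theorem 2 now proves the discrete-time statement.

For the other two walks, the time of the $n$th jump is $\sum_{i<n}E_i$ or $\sum_{i<n}E_i/\pi_{X_i}$, with independent standard exponentials $E_i$. After division by $n$, these converge almost surely to positive finite constants, by the ergodic theorem. The invariance principles follow by time change.

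Finally, assume the inverse moment condition. Then $\mathcal C_\infty=\mathbb Z^d$. The discrete-time limiting variance in direction $v$ is $\mathrm E_\mu(v\cdot Z_1-v\cdot F)^2$, where $v\cdot F\in\mathcal G$. This is at least

$$\frac1{\mathbb E\pi_0}\inf_{u\text{ bounded}}\sum_{i=1}^d\mathbb E\big[c_{0,e_i}(v_i-u\circ\tau_{e_i}+u)^2\big]\ \ge\ \frac1{\mathbb E\pi_0}\sum_{i=1}^d\frac{v_i^2}{\mathbb E[1/c_{0,e_i}]} .$$

The last step is Cauchy–Schwarz, using $\mathbb E[u\circ\tau_{e_i}-u]=0$. ∎

## 4. Proof of Theorem 1

We first show that a solution cannot concentrate on the set where the maximal function of $w^{-1}$ is bounded. Almost every trajectory spends a fixed fraction of every large time scale in such a set. From this we deduce that most of the mass spreads diffusively, and we homogenize that part.

### 4.1 Preliminaries

We use two ergodic theorems [20]. For $g\in L^1(\mathbb P)$, almost surely,

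$$g(R^2t,Rx)\rightharpoonup\mathbb Eg\quad\text{weakly in }L^1_{\rm loc}\text{ as }R\to\infty .\tag{4.1}$$

This follows from Tempelman's theorem for increasing boxes, applied to $g$ and to $|g|\mathbf 1_{\{|g|>N\}}$. Weak convergence in $L^1$ implies equi-integrability. We may therefore pass to the limit in products of (4.1) with uniformly bounded functions that converge in measure.

Second, Wiener's maximal theorem gives $\mathcal M(w^{-1})(0)<\infty$ almost surely. Here $\mathcal M$ is the centred Hardy–Littlewood maximal operator in $x$.

By (4.1), $w(B_\rho)\le C\rho^d$ for $\rho\ge1$. Constants in estimates for a fixed environment may depend on $\omega$.

Let $V$ be the completion of $C_c^\infty$ for the norm $\|v\|_{L^2_w}+\|\nabla v\|_{L^2_w}$. Since $w^{-1}\in L^1_{\rm loc}$, we have $V\subset W^{1,1}_{\rm loc}$. The space $V$ is stable under truncation and under multiplication by bounded Lipschitz functions.

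For $f\in L^2_w$, Lions' theorem gives a unique solution

$$u=\Gamma(\cdot,s)f\in C([s,\infty);L^2_w)\cap L^2_{\rm loc}([s,\infty);V)$$

of (1.1) with $u(s)=f$. For $w\in A_2$ this is the fundamental solution of [8]. Galerkin approximation shows that it depends measurably on $(\omega,s)$.

Testing with $u_-$ and $(u-K)_+$, and doing the same for the adjoint equation, shows that $\Gamma(t,s)$ preserves positivity and contracts $L^\infty$ and $L^1_w$.

Next we use Davies' method, as in [8, §4]. If $\psi$ is bounded and $|\nabla\psi|\le\ell$, testing with $e^{2\psi}u$ gives

$$\|e^\psi u(t)\|_{L^2_w}^2+\lambda\int_s^t\|e^\psi\nabla u\|_{L^2_w}^2\le e^{C\ell^2(t-s)}\|e^\psi f\|_{L^2_w}^2 .\tag{4.2}$$

For compactly supported $f$, take $\psi=|x|\wedge N$ and let $N\to\infty$. By the volume bound, $u$ and $\nabla u$ are integrable for $dw\,dt$ on bounded time intervals. Testing with expanding cutoffs shows that $\Gamma(t,s)$ preserves $\int f\,dw$. The same holds for its adjoint, so $\Gamma(t,s)1=1$.

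Optimizing (4.2) gives $\|\mathbf 1_{E'}\Gamma(t,s)\mathbf 1_E\|_{L^2_w\to L^2_w}\le e^{-c\operatorname{dist}(E,E')^2/(t-s)}$. Apply Cauchy–Schwarz on annuli of width $r$ and sum. If $\operatorname{supp}g\subset\overline B_\rho$, $t-s\le T$ and $r^2\ge T\ge1$, we obtain

$$\int_{|x|>\rho+r}|\Gamma(t,s)g|\,dw\le C(\rho+r)^{d/2}e^{-cr^2/T}\|g\|_{L^2_w}.\tag{4.3}$$

By (4.1) and the volume bound, $\int\gamma_t\,dw\to1$ for any positive definite $\Sigma$. By linearity and $L^1_w$ contraction, it therefore suffices to treat bounded, compactly supported $f\ge0$ with $\int f\,dw=1$. Fix such an $f$ and put $u(t)=\Gamma(t,0)f$. The exceptional sets of environments below do not depend on $f$.

### 4.2 No concentration on the good set

Let $G_M=\{x:w(x)\le M,\ \mathcal M(w^{-1})(x)\le M\}$. Using this maximal function to recover a Sobolev inequality is an idea of Ba and Mathieu [7]. We combine it with the truncation method for $L^1$ data [13].

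**Lemma 7.** *For every $K>0$,*

$$\int_0^\infty\!\!\int_{G_M\cap\{u(t)>K\}}u\,dw\,dt\le C_MK^{-2/d}.$$

*Proof.* Let $v=u\wedge K$. Then $\int v(t)^2\,dw\le K$. Testing the equation with $v$ gives $\lambda\int_0^\infty\!\int|\nabla v|^2\,dw\,dt\le K$.

For almost every $t$, almost every $x\in G_M$ and every $r>0$, the Poincaré inequality on dyadic balls and Cauchy–Schwarz give

$$\begin{aligned}v(t,x)&\le\frac1{|B_r|}\int_{B(x,r)}v\,dy+Cr\,\mathcal M|\nabla v|(x)\\&\le C(MKr^{-d})^{1/2}+Cr\big(M\,\mathcal M(w|\nabla v|^2)(x)\big)^{1/2}.\end{aligned}$$

Choose $r=C_MK^{-1/d}$ so that the first term equals $K/2$. Then $\mathcal M(w|\nabla v|^2)\ge c_MK^{2+2/d}$ almost everywhere on $G_M\cap\{u(t)>K\}$. The weak $(1,1)$ inequality gives

$$\int_0^\infty|G_M\cap\{u(t)>K\}|\,dt\le C_MK^{-1-2/d}.$$

Apply this at the levels $2^mK$, multiply by $2^{m+1}KM$, and sum over $m\ge0$. ∎

### 4.3 Most of the mass spreads diffusively

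A positive mass-preserving operator on $L^1_w$ is induced by a Markov kernel. For $g\ge0$, let $\mathbf P_{s,g}$ be the law of the chain $(Y_n)_{n\ge0}$ with initial measure $g\,dw$, whose $n$th step transports densities by $\Gamma(s+n,s+n-1)$. The measure $\mathbf P_{s,1}$ is $\sigma$-finite, and $\mathbf P_{s,g}\ll\mathbf P_{s,1}$.

**Lemma 8.** *Almost surely, for almost every $s$, the following holds $\mathbf P_{s,1}$-almost everywhere. For each integer $M$, the limit $\ell_M=\lim_n\frac1n\#\{i<n:Y_i\notin G_M\}$ exists, and $\ell_M\to0$ as $M\to\infty$.*

*Proof.* Let $Q=[0,1)^d$ and $\eta_n=\tau_{n,Y_n}\omega$. The measure $\mathbb P(d\omega)\mathbf P_{0,\mathbf 1_Q}$ has mass $\mathbb Ew=1$. We claim that $(\eta_n)$ is stationary under it.

For measurable $\Phi\ge0$, split according to the cube $z+Q$, $z\in\mathbb Z^d$, that contains $Y_1$, and translate by $-z$. This gives the first equality in

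$$\begin{aligned}\mathbb E\mathbf E_{0,1}[\mathbf 1_Q(Y_0)\Phi(\eta_1,\eta_2,\dots)]&=\mathbb E\mathbf E_{0,1}[\mathbf 1_Q(Y_1)\Phi(\eta_1,\eta_2,\dots)]\\&=\mathbb E\mathbf E_{0,1}[\mathbf 1_Q(Y_0)\Phi(\eta_0,\eta_1,\dots)].\end{aligned}$$

The second uses $\Gamma(1,0)1=1$ and stationarity in time. This proves the claim.

The indicator $\mathbf 1_{G_M}(Y_n)$ is a fixed function of $\eta_n$. By Birkhoff's theorem, $\ell_M$ exists and has mean $\mathbb E[w\mathbf 1_{\{0\notin G_M\}}]$, which tends to zero. Since $\ell_M$ decreases with $M$, it tends to zero almost surely. Stationarity gives the same result for every cube $z+Q$ and every $s$. Fubini's theorem finishes the proof. ∎

**Proposition 9.** *Almost surely, for every $\varepsilon>0$ there is $L$ with the following property. For all large $k$, there are $t_k\in[4^{k+1},4^{k+1}+1]$ and a function $f_k$ such that*

$$0\le f_k\le u(t_k),\qquad f_k\le(L2^{-k})^d\,\mathbf 1_{\{|x|\le4L2^k\}},\qquad\int f_k\,dw\ge1-\varepsilon .$$

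*Proof.* Choose $\sigma$ uniformly in $[0,1]$, and run the chain with law $\mathbf P_{\sigma,u(\sigma)}$. Call the joint law $\mathbf P$. Given $\sigma$, the variable $Y_n$ has density $u(\sigma+n)$ with respect to $dw$. Put $I_j=[4^j,4^{j+1})\cap\mathbb N$ and $\widehat Y_j=Y_{4^{j+1}}$.

By Lemma 8, we can fix $M$ and $j_0$ so that the event

$$A=\big\{\#\{n\in I_j:Y_n\in G_M\}\ge4^j\text{ for all }j\ge j_0\big\}$$

has probability at least $1-\varepsilon/4$.

*Low density at every scale.* Let $L\ge4$ and $k>j_0$. For $j_0\le j\le k$, set

$$K_j=(L2^{k-2j})^d,\qquad E_j=\{u(\sigma+n,Y_n)\le K_j\text{ for some }n\in I_j\}.$$

On $A\setminus E_j$, at least $4^j$ indices $n$ satisfy both $Y_n\in G_M$ and $u(\sigma+n,Y_n)>K_j$. The expected number of such indices is the integral in Lemma 7. Hence

$$\sum_{j=j_0}^k\mathbf P(A\setminus E_j)\le\sum_{j=j_0}^kC_M4^{-j}K_j^{-2/d}\le2C_ML^{-2}.\tag{4.4}$$

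We claim that, given $\sigma$, the law of $\widehat Y_j$ restricted to $E_j$ has density at most $K_j$. For $n\in I_j$, let $v_n$ be the density of $Y_n$ restricted to the event that $u(\sigma+i,Y_i)\le K_j$ for some $4^j\le i\le n$. Put $v_{4^j-1}=0$. Then $v_n=u(\sigma+n)$ on $\{u(\sigma+n)\le K_j\}$, and $v_n=\Gamma(\sigma+n,\sigma+n-1)v_{n-1}$ elsewhere. The claim follows by induction and $L^\infty$ contraction.

*Displacement between scales.* Put $r_j=L2^{(k+j)/2}$, $\rho_{j_0}=L2^k$ and $\rho_{j+1}=\rho_j+r_j$. Then $\rho_k\le4L2^k$. A subprobability density bounded by $K_j$ has $L^2_w$ norm at most $K_j^{1/2}$. For $j_0\le j<k$, the Markov property and (4.3) with $T=4^{j+2}$ give

$$\mathbf P\big(E_j,\ |\widehat Y_j|\le\rho_j,\ |\widehat Y_{j+1}|>\rho_{j+1}\big)\le CL^d2^{d(k-j)}e^{-cL^22^{k-j}}.\tag{4.5}$$

Choose $L$, independently of $k$, so that (4.4) and the sum of (4.5) over $j$ are each at most $\varepsilon/4$. For large $k$ we also have $\mathbf P(|\widehat Y_{j_0}|>L2^k)\le\varepsilon/4$. A union bound gives

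$$\mathbf P\big(E_k,\ |\widehat Y_k|\le4L2^k\big)\ge1-\varepsilon .$$

Choose $\sigma$ for which the conditional probability of this event is at least $1-\varepsilon$. Put $t_k=\sigma+4^{k+1}$, and let $f_k$ be the density of $\widehat Y_k$ restricted to this event. ∎

### 4.4 Approximate correctors

Let $\mathbb Q=w\mathbb P$. In this subsection, norms are those of $L^2(\mathbb Q)$.

Let $\mathcal D$ be the span of the functions $\iint g(\tau_{-t,-x}\omega)\zeta(t,x)\,dt\,dx$, with $g$ bounded and $\zeta\in C_c^\infty$. It is dense in $L^2(\mathbb Q)$. Since $L^2(\mathbb Q)\subset L^1(\mathbb P)$, integration by parts under $\mathbb P$ shows that the spatial gradient on $\mathcal D$ is closable. Denote its closure by $\nabla$. Then $\mathbb E\nabla\phi=0$ for every $\phi\in\operatorname{dom}\nabla$.

Because $w$ does not depend on time, the time shifts form a strongly continuous unitary group on $L^2(\mathbb Q)$. This group commutes with $\nabla^*\nabla$. Let $\partial_t$ be its generator.

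**Lemma 10.** *For each unit vector $e$ and each $\eta>0$, there are $\phi\in\operatorname{dom}\nabla\cap\operatorname{dom}\partial_t$ and $h\in L^2(\mathbb Q)^d$, with $\|\nabla\phi\|\le\Lambda/\lambda$ and $\|h\|\le\eta$, such that $q=a^T(e+\nabla\phi)+h$ satisfies*

$$\mathbb E_{\mathbb Q}[q\cdot\nabla\psi-\psi\,\partial_t\phi]=0\qquad\text{for all }\psi\in\operatorname{dom}\nabla .\tag{4.6}$$

*Proof.* Let $\Pi_m$ be the joint spectral projection of $(\nabla^*\nabla,-\partial_t^2)$ for $[1/m,m]\times[0,m]$. The operator $\partial_t$ preserves the range of $\Pi_m$, and is bounded and skew there. By Lax–Milgram, there is $\phi_m$ in that range such that

$$J_m(\psi):=\mathbb E_{\mathbb Q}\big[a^T(e+\nabla\phi_m)\cdot\nabla\psi-\psi\,\partial_t\phi_m\big]$$

vanishes on the range. Testing with $\phi_m$ gives $\|\nabla\phi_m\|\le\Lambda/\lambda$.

For $\psi\in\operatorname{dom}\nabla$, the function $\psi-\Pi_m\psi$ is orthogonal to $\partial_t\phi_m$. Therefore

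$$|J_m(\psi)|=|J_m(\psi-\Pi_m\psi)|\le C\|\nabla(\psi-\Pi_m\psi)\| .$$

The right side is at most $C\|\nabla\psi\|$, and tends to zero as $m\to\infty$. So $J_m(\psi)=-\mathbb E_{\mathbb Q}[h_m\cdot\nabla\psi]$, where $h_m$ lies in the closure of the range of $\nabla$ and $h_m\rightharpoonup0$. By Mazur's lemma, a finite convex combination of the pairs $(\phi_m,h_m)$ has the required properties. ∎

Apply the lemma to the coordinate vectors to obtain $(\phi_i,h_i,q_i)$, and extend linearly in $e$. Along a sequence $\eta\to0$, the bounded matrices with columns $\mathbb E_{\mathbb Q}q_i$ converge to a matrix $\bar a$. Set $\Sigma=\bar a+\bar a^T$.

Taking $\psi=\phi$ in (4.6) gives $\mathbb E_{\mathbb Q}[q\cdot\nabla\phi]=0$. Thus, for $|e|=1$,

$$e\cdot\mathbb E_{\mathbb Q}q=\mathbb E_{\mathbb Q}[q\cdot(e+\nabla\phi)]\ge\lambda\|e+\nabla\phi\|^2-C\eta\ge\frac{\lambda}{\mathbb Ew^{-1}}-C\eta .$$

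The last step uses $\mathbb E(e+\nabla\phi)=e$ and Cauchy–Schwarz. Hence $\Sigma$ is positive definite.

We need two facts about the realizations of these countably many correctors.

First, mollifying in time shows that $\phi$ is a limit of elements of $\mathcal D$ in the graph norms of both $\nabla$ and $\partial_t$. By Fubini's theorem, its realization is almost surely a limit of smooth functions, locally in $L^2(dw\,dt)$ together with first derivatives. So its products with functions in $C_c^\infty$ are admissible test functions for (1.1).

Second, take $\psi\in\mathcal D$ in (4.6) and use stationarity. This shows that, almost surely,

$$\iint(q\cdot\nabla\zeta-\zeta\,\partial_t\phi)\,dw\,dt=0\tag{4.7}$$

for all $\zeta\in C_c^\infty$. By density, (4.7) holds for compactly supported $\zeta\in L^2(\mathbb R;V)$.

### 4.5 Passing to the limit

Put $w_R(x)=w(Rx)$ and $u_R(t,x)=R^du(R^2t,Rx)$. Let $\Gamma_R$ be the fundamental solution of the rescaled equation. We must show that $\int|u_R(1)-\gamma_1|\,w_R\,dx\to0$.

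We know that $\int u_R(1)w_R\,dx=1$ and $\int\gamma_1w_R\,dx\to1$. It therefore suffices to prove

$$\int(\varphi-u_R(1))_+\,w_R\,dx\to0\qquad\text{for every }\varphi\in C_c^\infty\text{ with }0\le\varphi\le\gamma_1 .\tag{4.8}$$

Fix $\varphi$, and take a sequence $R\to\infty$ that realizes the upper limit in (4.8). Fix $\varepsilon>0$, let $L$ be given by Proposition 9, and fix $0<\delta<\frac18$. Choose $k$ with $\delta R\le2^k<2\delta R$. For $t\ge s_R:=t_k/R^2$, define

$$v_R(t,x)=R^d\,[\Gamma(R^2t,t_k)f_k](Rx).$$

Then $0\le v_R\le\min\{u_R,(L/\delta)^d\}$, and $v_R(s_R)$ is supported in $\overline B_{8L\delta}$. The energy inequality gives

$$\int_{s_R}^\infty\mathcal E_R(t)\,dt\le C,\qquad\text{where }\mathcal E_R(t)=\int|\nabla v_R(t)|^2w_R\,dx .\tag{4.9}$$

Passing to a subsequence, we may assume that $s_R\to s\le16\delta^2$.

**Compactness.** Put $v_R(t)=v_R(s_R)$ for $t<s_R$. By the equation and (4.9), the functions $t\mapsto\int\zeta v_R(t)w_R\,dx$ are uniformly $\frac12$-Hölder for each $\zeta\in C_c^\infty(\mathbb R^d)$. Along a further subsequence, $w_Rv_R(t)\to v(t)$ in distributions for every $t$.

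The limit $v$ is nonnegative, bounded and weakly continuous in time, with mass at most one. The function $v(s)$ is supported in $\overline B_{8L\delta}$ and has mass at least $1-\varepsilon$.

Fix $t>s$ and a ball $B$. Along any subsequence on which $\mathcal E_R(t)\le N$, Cauchy–Schwarz and (4.1) for $w^{-1}$ bound $v_R(t)$ in $W^{1,1}(B)$. By Rellich's theorem, this subsequence is precompact in $L^1(B)$. By (4.1) for $w$, its only limit point is $v(t)$. Hence

$$\mathbf 1_{\{\mathcal E_R(t)\le N\}}\|v_R(t)-v(t)\|_{L^1(B)}\to0 .$$

By (4.9), the times $t>s_R$ with $\mathcal E_R(t)>N$ have measure at most $C/N$. Dominated convergence now gives $v_R\to v$ in $L^1_{\rm loc}((s,\infty)\times\mathbb R^d)$.

**The limit equation.** We use Tartar's oscillating test functions. Put $\phi_i^R(t,x)=R^{-1}\phi_i(R^2t,Rx)$, and let $q_i^R,h_i^R$ denote $q_i,h_i$ evaluated at $(R^2t,Rx)$.

Let $\zeta\in C_c^\infty((s,\infty)\times\mathbb R^d)$. Test the equation for $v_R$ with $\zeta+\sum_i\phi_i^R\partial_i\zeta$. Eliminate $\partial_t\phi_i^R$ by testing the rescaled form of (4.7) with $v_R\partial_i\zeta$. The result is

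$$\iint v_R\Big(\partial_t\zeta+\sum_iq_i^R\cdot\nabla\partial_i\zeta\Big)w_R=-\sum_i\iint\partial_i\zeta\;h_i^R\cdot\nabla v_R\;w_R+O(R^{-1}).$$

The error consists of the terms containing an undifferentiated $\phi_i^R$. It is bounded using (4.9) and (4.1) for $w\phi_i^2$. Similarly, (4.9) and (4.1) for $w|h_i|^2$ bound the upper limit of the absolute value of the right side by $C\eta$.

Let $R\to\infty$, using (4.1) for $w$ and $wq_i$ on the left. Then let $\eta\to0$. We obtain

$$\partial_tv=\tfrac12\operatorname{div}(\Sigma\nabla v).$$

Since $v$ is bounded and weakly continuous, $v(t)=\gamma_{t-s}*v(s)$.

**Convergence at time one.** Let $\frac12<t<1$. Test the equation for $z=\Gamma_R(\cdot,t)\varphi$ with $z-\varphi$. This gives

$$\int|z(1)-\varphi|^2w_R\le C(1-t)\int|\nabla\varphi|^2w_R .$$

Since $z\ge0$ and $\varphi$ has compact support, $\int(\varphi-z(1))_+w_R\le C_\varphi\sqrt{1-t}$. Also $u_R(1)\ge\Gamma_R(1,t)v_R(t)$. Positivity and conservation of mass therefore give

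$$\int(\varphi-u_R(1))_+w_R\le C_\varphi\sqrt{1-t}+\int(\varphi-v_R(t))_+w_R .$$

Average over $t\in(1-b,1)$, let $R\to\infty$, and then let $b\to0$. Using $\varphi\le\gamma_1$, we obtain

$$\limsup_R\int(\varphi-u_R(1))_+w_R\le\|\gamma_1-\gamma_{1-s}*v(s)\|_{L^1(dx)}\le\varepsilon+C_\Sigma(L\delta+\delta^2).$$

The constant $L$ does not depend on $\delta$. Letting $\delta\to0$ and then $\varepsilon\to0$ proves (4.8), and with it Theorem 1. ∎
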